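\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Riemann--Roch formula on CR manifolds]{Riemann--Roch formula and lower bounds for Kohn--Rossi cohomology on strongly pseudoconvex CR manifolds}
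\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact strongly pseudoconvex CR manifold of dimension $2n-1\geqslant5$, with no symmetry assumed, and let $L$ be a CR line bundle over $X$. We prove an asymptotic Riemann--Roch formula and strong Morse inequalities for the finite dimensional Kohn--Rossi groups of $L^k$. The integrand is that of Hsiao and Marinescu, while the limits of integration come from a Monge--Amp\`ere boundary problem. In dimension five this gives the exact growth of $H^1_b(X,L^k)$. We also show that the total dimension of these groups is comparable, uniformly in $L$, to the $n$-th power of the distance from $c_1(L)$ to the classes which extend to the Stein filling of $X$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Our aim is to find the size of the Kohn--Rossi cohomology of CR line bundles on a strongly pseudoconvex manifold. On compact complex manifolds, Demailly's theory \cite{De85} consists of weak Morse inequalities, strong Morse inequalities and an asymptotic Riemann--Roch formula. The first give upper bounds. The other two are the tools that produce cohomology classes.

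Getzler \cite{Ge89} computed heat kernel asymptotics for high powers of a line bundle on a strongly pseudoconvex CR manifold. Hsiao and Marinescu \cite{HM12} proved weak Morse inequalities under condition $Y(q)$, and strong ones when $Y(j)$ holds for all $j\leqslant q$ or for all $j\geqslant q$. Hsiao and Zhu \cite{HZ} gave a heat kernel proof. On a strongly pseudoconvex manifold both $Y(0)$ and $Y(n-1)$ fail, and the cohomology in these two degrees is infinite dimensional. So in this basic case only the upper bounds survive. In the presence of a transversal circle action one can treat the Fourier components one at a time, as in Hsiao--Li \cite{HsL16}.

Here we obtain the missing statements without any group action. Each of the two infinite dimensional degrees is accounted for by one function on $X$, which we call a critical frequency. We also show that a topological condition, with no hypothesis on the curvature of $L$, forces the growth of order $k^n$ allowed by \cite{HM12}.

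By Kohn--Rossi \cite{KR65} and Yau \cite{Ya81}, the groups in question are local cohomology groups of isolated singularities, and our method owes much to the algebraic theory of these. The approximation in \S3 is a form of the local Fujita theorem of Fulger \cite{Fu13}. The comparison of nef extensions of $L$ and $L^{-1}$ comes from Boucksom--de Fernex--Favre \cite{BFF12}. Computing $H^1$ from Riemann--Roch and two volumes is the device used on surfaces by Demailly \cite{De11}. Related questions for powers of ideals and for Cohen--Macaulay modules are studied in \cite{CHST05,DM19} and \cite{DK16}.

\subsection{Terminology and notations}
Throughout, $X$ is a compact connected strongly pseudoconvex CR manifold of dimension $2n-1$, $n\geqslant3$. We fix a contact form $\theta$ such that $d\theta$ is positive on the complex tangent bundle $HX$, and put
\[
d\mu=\frac{1}{(n-1)!}\,\theta\wedge(d\theta)^{n-1},\qquad d^c=\frac1{4\pi i}(\partial-\ddbar).
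\]

The manifold $X$ is the smooth boundary of a unique normal Stein space $V$, whose singular set $S$ is finite \cite{BdM75,HL75,Oh84}. We write $U=V\setminus S$. A \emph{model} is a resolution $\pi:M\to V$ which is the blow-up of an ideal cosupported in $S$, and for which $E=\pi^{-1}(S)=\bigcup E_i$ is a simple normal crossing divisor. We identify $M\setminus E$ with $U$ and put $\overline M=M\cup X$. Any finite set of models is dominated by a further one. On each model there is an effective divisor $Z_M$, with support $E$, such that $-Z_M$ is ample. The words \emph{ample} and \emph{nef} on a model are always relative to $\pi$. Line bundles on $M$ are written additively, and $K$ is the canonical bundle. The case $S=\emptyset$, $M=V$ is allowed.

\subsection{CR line bundles and their critical frequencies}
Let $L$ be a CR line bundle over $X$, that is, one with smooth CR transition functions. For $1\leqslant q\leqslant n-2$ the number $h^q_b(L)=\dim H^q_b(X,L)$ is finite.

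Choose a Hermitian metric $h$ on $L$ and a unitary connection $\nabla$ which restricts to $\ddbar_b$ on $T^{0,1}X$. The other such connections are $\nabla-2\pi i f\theta$ with $f$ real. The form $\Omega=\frac i{2\pi}\nabla^2$ has type $(1,1)$ on $HX$. Define $\cD(x,s)$ by
\[
\theta\wedge(\Omega+s\,d\theta)^{n-1}=\cD(x,s)\,\theta\wedge(d\theta)^{n-1},\qquad x\in X,\ s\in\R.
\]
This is a monic polynomial in $s$ with real roots $s_1(x)\geqslant\dots\geqslant s_{n-1}(x)$. The restriction of $\Omega+s\,d\theta$ to $H_xX$ has $q$ negative eigenvalues for $s_{q+1}(x)<s<s_q(x)$. In this normalization the weak Morse inequalities of \cite{HM12} read
\begin{equation}\label{e:HM}
h^q_b(L^k)\leqslant k^n\int_X\int_{s_{q+1}}^{s_q}|\cD|\,ds\,d\mu+o(k^n),\qquad1\leqslant q\leqslant n-2.
\end{equation}

By Lewy's theorem the transition functions extend to a collar of $X$ in $V$. Since $n\geqslant3$, the resulting bundle extends uniquely to a reflexive coherent sheaf $\cL$ on $V$, see Siu \cite{Si71}. On $U$ this sheaf is a line bundle, still denoted by $L$. An \emph{extension} of $L$ is a $\Q$-line bundle on a model of the form $P=(\pi^*\cL)^{**}+F$, where $F$ is a $\Q$-divisor supported on $E$.

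Let $\tilde h$ be a metric on $P$ which is smooth on $\overline M$ and equal to $h$ on $X$. Its Chern connection restricts on $X$ to $\nabla-2\pi i\sigma\theta$ for a smooth real function $\sigma$. We call $\sigma$ the \emph{frequency} of $(P,\tilde h)$. The Chern form $\omega$ of $\tilde h$ satisfies
\begin{equation}\label{e:freq}
\omega|_{TX}=\Omega+d(\sigma\theta).
\end{equation}
We say that $(P,\tilde h)$ is a \emph{positive extension} if $\omega>0$ on $\overline M$. Positive extensions exist (see \S3.3), and by \eqref{e:freq} they satisfy $\sigma>s_1$.

\begin{defn}
The \emph{critical frequencies} of $(L,h,\nabla)$ are the functions
\[
\nu_+(x)=\inf\sigma(x),\qquad \nu_-(x)=-\inf\sigma'(x).
\]
Here $\sigma$ runs over the frequencies of positive extensions of $L$, and $\sigma'$ over those of $L^{-1}$ with the dual metric and connection.
\end{defn}

These functions are bounded and semicontinuous, and $\nu_-\leqslant s_{n-1}\leqslant s_1\leqslant\nu_+$. They are not local invariants, see \S6.2.

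\subsection{The main results}
We begin with the Riemann--Roch formula.

\begin{thm}\label{t:RR}
For every Hermitian CR line bundle $L$ over $X$ we have, as $k\to\infty$,
\[
\sum_{q=1}^{n-2}(-1)^qh^q_b(L^k)=k^n\int_X\int_{\nu_-(x)}^{\nu_+(x)}\cD(x,s)\,ds\,d\mu(x)+o(k^n).
\]
\end{thm}

For $n=3$ there is only one term on the left, and we obtain the exact defect in \eqref{e:HM}.

\begin{cor}\label{c:five}
If $\dim X=5$, then
\[
\lim_{k\to\infty}\frac{h^1_b(L^k)}{k^3}=\int_X\Big(\int_{s_2}^{s_1}|\cD|\,ds-\int_{s_1}^{\nu_+}|\cD|\,ds-\int_{\nu_-}^{s_2}|\cD|\,ds\Big)d\mu.
\]
In particular, \eqref{e:HM} is an asymptotic equality if and only if $\nu_+=s_1$ and $\nu_-=s_2$ almost everywhere.
\end{cor}

The strong Morse inequalities hold at both ends of the range $1\leqslant q\leqslant n-2$.

\begin{thm}\label{t:strong}
For $1\leqslant q\leqslant n-2$ we have, as $k\to\infty$,
\begin{align}
\sum_{j=1}^{q}(-1)^{q-j}h^j_b(L^k)&\leqslant(-1)^qk^n\int_X\int_{s_{q+1}}^{\nu_+}\cD\,ds\,d\mu+o(k^n),\label{e:low}\\
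\sum_{j=q}^{n-2}(-1)^{j-q}h^j_b(L^k)&\leqslant(-1)^qk^n\int_X\int_{\nu_-}^{s_q}\cD\,ds\,d\mu+o(k^n).\label{e:top}
\end{align}
\end{thm}

The next theorem concerns all CR line bundles at once. Fix a norm on
\[
\mathcal H=\operatorname{coker}\big(H^2(V,\R)\to H^2(X,\R)\big),
\]
and let $\norm L$ be the norm of the image of $c_1(L)$. If $X$ is the link of an isolated singularity, then $V$ is contractible and $\mathcal H=H^2(X,\R)$.

\begin{thm}\label{t:size}
There is a constant $C>0$ such that every CR line bundle $L$ over $X$ satisfies
\[
C^{-1}\norm L^n-C\;\leqslant\;\sum_{q=1}^{n-2}h^q_b(L)\;\leqslant\;C\norm L^n+C.
\]
\end{thm}

\begin{cor}
If $c_1(L)$ extends to a real class on $V$, the numbers $h^q_b(L^k)$, $1\leqslant q\leqslant n-2$, are bounded in $k$. Otherwise their sum lies between two positive multiples of $k^n$ for all large $k$. In particular, the limit in Corollary \ref{c:five} is positive exactly when $c_1(L)$ does not extend to $V$.
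\end{cor}

\begin{rem}
For $n\geqslant4$ we do not compute the growth of the individual groups. Our arguments use the Stein filling, so they say nothing about Levi forms of mixed signature or about the embedding problem for them considered in \cite{HM12}.
\end{rem}

\subsection{Sketch of the proof of Theorem \ref{t:RR}}
Take a positive extension $P$ and a negative extension $Q$ of $L$. They differ by an effective compact divisor $G$. In degrees $1,\dots,n-2$ the cohomology of $kQ$ on the thickened divisor $kG$ is the Kohn--Rossi cohomology of $L^k$. Riemann--Roch on $kG$ and Stokes' formula give the integral of $\cD$ between the two frequencies, up to an error at each end. The error at the upper end is the Monge--Amp\`ere mass of $P$ plus the density of those sections of $L^k$ which are not sections of $kP$. We show that this error is exactly the integral of $\cD$ between $\nu_+$ and the frequency of $P$.

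The reduction to the divisor $G$ is carried out in \S2, and the error is computed in \S3. Theorems \ref{t:RR} and \ref{t:strong} are proved in \S4 and Theorem \ref{t:size} in \S5. Two examples are given in \S6.

\section{Kohn--Rossi cohomology and the exceptional divisor}

\subsection{Reduction to a compact divisor}
We use four known facts. First, for $1\leqslant q\leqslant n-2$,
\begin{equation}\label{e:KR}
h^q_b(L)=\dim H^q(U,L)=\sum_{y\in S}\ell\big(H^{q+1}_{\mathfrak m_y}(\cL_y)\big),
\end{equation}
where $\ell$ denotes length. See \cite{KR65,Ya81}; the proof, written there for bundles of forms, applies to any holomorphic bundle that is smooth up to $X$. Next, for a line bundle $F$ on a model,
\begin{align}
H^q(M,K+F)&=0&&\text{if $F$ is ample and $q\geqslant1$},\label{e:van}\\
H^q_E(M,F)&\cong H^{n-q}(M,K-F)^*&&\text{if $q\leqslant n-1$},\label{e:dual}
\end{align}
see \cite{GR70} and \cite{Ka86}. Finally, by the negativity lemma \cite[Lemma 3.39]{KM98}, an exceptional divisor $G$ of a projective modification is effective if $-G$ is relatively nef.

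A pair of line bundles $(P,Q)$ on $M$ is \emph{admissible} if $Q=P+G$ with $G$ effective and supported on $E$, and if $P-K$ and $-Q$ are ample. We regard $G$ as a projective scheme.

\begin{prop}\label{p:G}
If $(P,Q)$ is admissible, then
\begin{align*}
H^0(G,Q)&\cong H^0(U,P)/H^0(M,P),\\
H^q(G,Q)&\cong H^q(M,Q)\quad(q\geqslant1),\qquad H^q(M,Q)\cong H^q(U,P)\quad(q\leqslant n-2).
\end{align*}
\end{prop}

\begin{proof}
By \eqref{e:van} and \eqref{e:dual} we have $H^q_E(M,Q)=0$ for $q\leqslant n-1$. This gives the last isomorphism. By \eqref{e:van} we also have $H^q(M,P)=0$ for $q\geqslant1$. The other two isomorphisms follow from the sequence $0\to\cO(P)\to\cO(Q)\to\cO_G(Q)\to0$.
\end{proof}

If $P_0$ and $P_1$ differ by a divisor supported on $E$, we write
\[
P_1^n-P_0^n=(P_1-P_0)\cdot\sum_{j=0}^{n-1}P_0^j\cdot P_1^{n-1-j}.
\]
The right side is an intersection number on a compact divisor. If $P_1-P_0$ is effective, the Riemann--Roch theorem gives, for divisible $k$,
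\begin{equation}\label{e:chi}
\chi\big(k(P_1-P_0),kP_1\big)=\frac{k^n}{n!}(P_1^n-P_0^n)+O(k^{n-1}).
\end{equation}

\subsection{Dependence on the line bundle}
Fix a model $M$. Line bundles on $M$, modulo those of degree zero on all curves in $E$, form a lattice in a finite dimensional real vector space $N(M)$. Let $|\cdot|$ be a norm on $N(M)$.

\begin{lem}\label{l:twist}
For every $b>0$ there is $C>0$ with the following property. Let $R\geqslant1$, let $G$ be an effective divisor on $E$ with coefficients at most $R$, and let $F$, $B$ be line bundles with $|F|\leqslant R$, $|B|\leqslant b$. Then for all $q$,
\[
|h^q(G,F+B)-h^q(G,F)|\leqslant CR^{n-1}.
\]
\end{lem}

\begin{proof}
We recall a standard estimate. Let $Y$ be a smooth projective variety of dimension $e$ and degree at most $d$, and let $F$ be a line bundle on $Y$ such that $\cO(a)\pm F$ are nef, $a\geqslant1$. Then
\begin{equation}\label{e:std}
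h^q(Y,F)\leqslant C(e,d)\,a^e.
\end{equation}
Indeed, by induction on $e$, each of $O(a)$ successive twists by $\cO(\pm1)$ changes $h^q$ by $O(a^{e-1})$. After $O(a)$ twists $h^q$ is zero, by Kodaira vanishing if $q<e$ and by Serre duality if $q=e$.

By \eqref{e:van} and Castelnuovo--Mumford regularity there is a line bundle $A$ such that $A+B$ is globally generated whenever $|B|\leqslant b$. Take general divisors $H\in|A|$ and $H'\in|A+B|$. They define injections of $\cO_G(F+B)$ and of $\cO_G(F)$ into $\cO_G(F+A+B)$, whose cokernels are line bundles on $G\cap H$ and $G\cap H'$. Removing the components of $G$ one at a time, we filter each cokernel by $O(R)$ line bundles of norm $O(R)$ on the varieties $E_i\cap H$ or $E_i\cap H'$. These varieties are smooth, of dimension $n-2$ and of bounded degree. By \eqref{e:std} the cohomology of both cokernels has dimension $O(R^{n-1})$.
\end{proof}

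\begin{lem}\label{l:class}
The rule $F\mapsto c_1(F)|_X$ defines a linear map $N(M)\to\mathcal H$ whose kernel is spanned by the classes of the $E_i$.
\end{lem}

\begin{proof}
We use real coefficients. A numerically trivial line bundle on the projective variety $E$ has zero Chern class. So if $F=0$ in $N(M)$, then $c_1(F)$ comes from $H^2(M,E)=H^2(V,S)$, and the map is well defined.

Suppose that $c_1(F)|_X=\beta|_X$ with $\beta\in H^2(V)$. Then $c_1(F)-\pi^*\beta$ comes from $H^2(\overline M,X)=H_{2n-2}(M)$. The Stein space $V$ has no homology above degree $n$, and $2n-2>n$. Hence $H_{2n-2}(M)$ is spanned by the $E_i$. Since $\pi^*\beta$ vanishes on curves in $E$, the lemma follows.
\end{proof}

\begin{prop}\label{p:lip}
There is $C>0$ such that, for all CR line bundles $L$, $B$ and $1\leqslant q\leqslant n-2$,
\[
|h^q_b(L\otimes B)-h^q_b(L)|\leqslant C(1+\norm B)(1+\norm L+\norm B)^{n-1}.
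\]
\end{prop}

\begin{proof}
By Lemma \ref{l:class}, $L$ and $B$ have integral extensions of norms at most $C(1+\norm L)$ and $C(1+\norm B)$. Using generators of the lattice, write the second one as a sum of at most $C(1+\norm B)$ line bundles whose norms are at most a fixed number $b$. By \eqref{e:KR} it suffices to show that
\[
|\dim H^q(U,F+B_1)-\dim H^q(U,F)|\leqslant CR^{n-1}\quad\text{if }|F|\leqslant R,\ |B_1|\leqslant b,\ R\geqslant1.
\]
For a suitable integer $t=O(R)$, the pair $(F-tZ_M,F+tZ_M)$ and its translate by $B_1$ are admissible. Now apply Proposition \ref{p:G} and Lemma \ref{l:twist} with $G=2tZ_M$.
\end{proof}

In particular $h^q_b(L^{k+1})=h^q_b(L^k)+O(k^{n-1})$. \emph{In all asymptotic statements we may therefore take $k$ divisible by any fixed integer, and we shall do so.}

Let $P$ and $P'$ be ample extensions of $L$ and $L^{-1}$ on $M$, and let $G=-P-P'$. By the negativity lemma $G$ is effective. For large $k$ both $(kP,-kP')$ and $(kP',-kP)$ are admissible, with the same divisor $kG$. The dualizing sheaf of $kG$ is $K+kG$. Serre duality and Lemma \ref{l:twist} give
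\begin{equation}\label{e:sym}
h^q(kG,-kP')=h^{n-1-q}(kG,K-kP)=h^{n-1-q}(kG,-kP)+O(k^{n-1}).
\end{equation}
Together with Proposition \ref{p:G} this yields
\begin{equation}\label{e:sym2}
h^q_b(L^k)=h^{n-1-q}_b(L^{-k})+O(k^{n-1}),\qquad1\leqslant q\leqslant n-2.
\end{equation}

\section{The critical frequencies}

For a bounded measurable function $\sigma$ on $X$ put
\[
\Phi(\sigma)=\int_X\int_0^{\sigma(x)}\cD(x,s)\,ds\,d\mu(x).
\]

\subsection{Stokes' formula}
Let $\rho$ be a defining function of $X$, negative in $V$, with $d^c\rho|_{TX}=\theta$. Suppose that $u=f\rho$ near $X$. If we replace a metric $\tilde h$ by $\tilde he^{-u}$, then its Chern form changes by $dd^cu$, and its connection on $X$ changes by $-2\pi i\,d^cu=-2\pi if\theta$. So the frequency increases by $f|_X$.

\begin{lem}\label{l:stokes}
Let $(P_0,h_0)$, $(P_1,h_1)$ be metrized extensions of $(L,h)$ on one model, with Chern forms $\omega_0,\omega_1$ and frequencies $\sigma_0,\sigma_1$. Then
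\[
\int_M\omega_1^n-\int_M\omega_0^n=(P_1^n-P_0^n)+n!\big(\Phi(\sigma_1)-\Phi(\sigma_0)\big).
\]
\end{lem}

\begin{proof}
Give $P_1-P_0$ a metric for which its canonical section has length one near $X$. The Chern form $\gamma$ of this metric has compact support and is Poincar\'e dual to $P_1-P_0$. Hence
\[
\int_M\big((\omega_0+\gamma)^n-\omega_0^n\big)=P_1^n-P_0^n.
\]
We have $\omega_1=\omega_0+\gamma+dd^cu$, where $u=0$ and $d^cu=(\sigma_1-\sigma_0)\theta$ on $X$. Put $\sigma_t=(1-t)\sigma_0+t\sigma_1$. By Stokes' formula and \eqref{e:freq},
\[
\frac d{dt}\int_M(\omega_0+\gamma+t\,dd^cu)^n=n\int_X(\sigma_1-\sigma_0)\,\theta\wedge(\Omega+\sigma_td\theta)^{n-1}=n!\,\frac d{dt}\Phi(\sigma_t).
\]
Integrate over $0\leqslant t\leqslant1$.
\end{proof}

\subsection{The sections missed by an extension}
For an ample extension $P$ on $M$ let
\begin{equation}\label{e:a}
a(P)=\lim_{k\to\infty}k^{-n}\dim\big(H^0(U,L^k)/H^0(M,kP)\big).
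\end{equation}
Extensions on different models are compared by pulling them back to a common one.

\begin{lem}\label{l:fujita}
\textup{(i)} The limit \eqref{e:a} exists, and $a(P_0)-a(P_1)=(P_1^n-P_0^n)/n!$ for any two ample extensions.

\textup{(ii)} Let $P_1,\dots,P_r$ be ample extensions and let $\delta>0$. On some model dominating theirs there is an ample extension $P$ such that $a(P)<\delta$, and such that each $P-P_j$ has positive coefficients along all components of $E$.
\end{lem}

\begin{proof}
Let $\cL^{[k]}$ be the reflexive hull of $\cL^{\otimes k}$. Since $V$ is Stein, the dimension in \eqref{e:a} is the length of $\cL^{[k]}/\pi_*\cO(kP)$. We can therefore treat each $y\in S$ separately.

Isolated singularities, and modules on them which are locally free off the singular point, are algebraic \cite[\S3]{Ar69}. So $(V,y,\cL)$ is isomorphic to the germ of $(Y,y,\cO(W))$, where $Y$ is a normal projective variety, smooth outside $y$, and $W$ is a Weil divisor. A model gives a resolution $\tau:\widetilde Y\to Y$, and an extension gives a $\Q$-divisor on $\widetilde Y$ equal to $W$ outside $\tau^{-1}(y)$. We may add to $W$ a large ample divisor not passing through $y$. In this way any finitely many ample extensions become ample on their projective resolutions.

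If $Q$ is an integral extension with $-Q$ relatively ample, then $\tau_*\cO(kQ)=\cO(kW)$ by the negativity lemma. Thus $\vol(W)=\lim n!\,k^{-n}h^0(Y,kW)$ exists, being the volume of the big divisor $Q$. If $P$ is ample on $\widetilde Y$, then $H^1(Y,\tau_*\cO(kP))\subset H^1(\widetilde Y,kP)=0$ for large $k$. So the length at $y$ equals $h^0(Y,kW)-h^0(\widetilde Y,kP)$, and the contribution of $y$ to $a(P)$ is
\begin{equation}\label{e:avol}
\big(\vol(W)-P^n\big)/n!.
\end{equation}
This proves (i).

For (ii), add to $P_j$ a small positive multiple of the reduced exceptional divisor of its model, so that the result $P_j^+$ is still ample. For divisible $m$ each $mP_j^+$ is base point free. Hence $|mW|$ has no base point outside $y$. On a model dominating the given ones and resolving $|mW|$, let $mP^{(m)}$ be the moving part. Then $P^{(m)}$ is an extension, it is nef on $\widetilde Y$, and $P^{(m)}\geqslant P_j^+$. By Fujita's theorem \cite[Theorem 11.4.11]{La04}, $(P^{(m)})^n$ is as close to $\vol(W)$ as we wish for sufficiently divisible $m$.

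On the same model $M$, the extension $P_1-\eta'Z_M$ is ample on $\widetilde Y$ for small rational $\eta'>0$. Then
\[
P=(1-\eta)P^{(m)}+\eta(P_1-\eta'Z_M)
\]
is ample on $\widetilde Y$. By \eqref{e:avol} it has the required properties for small rational $\eta>0$.
\end{proof}

\subsection{The excess of a positive extension}
Every ample extension $P$ carries a metric making it a positive extension. To see this, start from a metric which extends $h$ and has positive curvature near $E$. Multiply it by $e^{-A\psi}$, where $A$ is large and $\psi$ is a plurisubharmonic defining function of $\overline M$ which is strictly plurisubharmonic off $E$.

The \emph{excess} of a positive extension with Chern form $\omega$ is
\[
e=a(P)+\frac1{n!}\int_M\omega^n\;\geqslant0.
\]

\begin{prop}\label{p:excess}
A positive extension of frequency $\sigma$ has excess $\Phi(\sigma)-\Phi(\nu_+)$.
\end{prop}

\begin{proof}
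By Lemma \ref{l:stokes} and Lemma \ref{l:fujita}(i), the number $\kappa=\Phi(\sigma)-e$ is the same for all positive extensions. We must show that $\kappa=\Phi(\nu_+)$.

Let $(P_j,h_j)$, $j=1,2$, be positive extensions with Chern forms $\omega_j$ and frequencies $\sigma_j$, and let $\delta>0$. We claim that there is a positive extension with
\begin{equation}\label{e:claim}
\sigma\leqslant\min(\sigma_1,\sigma_2),\qquad e<2\delta.
\end{equation}
Take $P$ and its model $M$ from Lemma \ref{l:fujita}(ii). Choose a metric $h_0$ making $P$ a positive extension, with Chern form $\omega_0$. For $0<\varepsilon<1$ consider the Dirichlet problem
\[
(\omega_0+dd^cv)^n=\varepsilon\,\omega_0^n,\qquad\omega_0+dd^cv>0\ \text{on }\overline M,\qquad v|_X=0.
\]
On a compact Hermitian manifold with boundary, a nondegenerate problem of this kind has a solution in $C^\infty(\overline M)$ as soon as it has a smooth subsolution \cite[Theorem 1.1]{GL10}. Here $0$ is a subsolution, so $v$ exists. It has no interior minimum, because $\varepsilon<1$. Thus $v\geqslant0$.

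On $\overline M\setminus E$ write $h_j=h_0e^{-u_j}$. Then $u_j=0$ on $X$ and $\omega_j=\omega_0+dd^cu_j$. Since $P-P_j$ has positive coefficients, $u_j$ tends to $-\infty$ at $E$. So $\{u_j\geqslant0\}$ is a compact subset of $\overline M\setminus E$, independent of $\varepsilon$. For small $\varepsilon$ we have $\omega_j^n>\varepsilon\omega_0^n$ on this set.

At a positive maximum of $u_j-v$ we would have $u_j>0$ and $0<\omega_j\leqslant\omega_0+dd^cv$, contradicting the last inequality. Hence $v-u_j\geqslant0$, with equality on $X$. By the remark at the start of \S3.1, the frequency of $(P,h_0e^{-v})$ is at most $\sigma_j$. Its excess is $a(P)+\frac{\varepsilon}{n!}\int_M\omega_0^n$, which is less than $2\delta$ for small $\varepsilon$. This proves \eqref{e:claim}.

It follows that $\inf\Phi(\sigma)=\kappa$. The function $t\mapsto\int_0^t\cD(x,s)\,ds$ is increasing for $t\geqslant s_1(x)$. So by \eqref{e:claim} the continuous functions $x\mapsto\int_0^{\sigma(x)}\cD\,ds$ form a downward directed family, with infimum $\int_0^{\nu_+(x)}\cD\,ds$. For such a family, integration against a Radon measure commutes with the infimum. Hence $\kappa=\Phi(\nu_+)$.
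\end{proof}

The polynomial attached to $L^{-1}$ is $(-1)^{n-1}\cD(x,-s)$. So for a positive extension $P'$ of $L^{-1}$, with Chern form $\omega'$ and frequency $\sigma'$, the proposition says that
\begin{equation}\label{e:excess2}
a(P')+\frac1{n!}\int_M\omega'^{\,n}=(-1)^n\big(\Phi(-\sigma')-\Phi(\nu_-)\big).
\end{equation}

\section{The Riemann--Roch formula and strong Morse inequalities}

Fix positive extensions $P$ of $L$ and $P'$ of $L^{-1}$ on one model $M$, with Chern forms $\omega,\omega'$ and frequencies $\sigma,\sigma'$. Then $Q=-P'$ is an extension of $L$ with Chern form $-\omega'$ and frequency $-\sigma'$. Let $G=Q-P$. Proposition \ref{p:G}, \eqref{e:KR} and \eqref{e:sym} give, for large $k$,
\begin{equation}\label{e:table}
h^q(kG,kQ)=\begin{cases}
k^na(P)+o(k^n),&q=0,\\
h^q_b(L^k),&1\leqslant q\leqslant n-2,\\
k^na(P')+o(k^n),&q=n-1.
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:RR}]
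By \eqref{e:chi} and \eqref{e:table},
\[
\lim_{k\to\infty}k^{-n}\sum_{q=1}^{n-2}(-1)^qh^q_b(L^k)=\frac{Q^n-P^n}{n!}-a(P)+(-1)^na(P').
\]
By Lemma \ref{l:stokes} the right side equals
\[
\Phi(\sigma)-\Phi(-\sigma')-\Big(a(P)+\frac1{n!}\int_M\omega^n\Big)+(-1)^n\Big(a(P')+\frac1{n!}\int_M\omega'^{\,n}\Big).
\]
Proposition \ref{p:excess} and \eqref{e:excess2} turn this into $\Phi(\nu_+)-\Phi(\nu_-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strong}]
We use Berman's strong Morse inequalities for a manifold with strongly pseudoconvex boundary \cite[Part 2]{Be05}. Let $F$ be a Hermitian line bundle on $\overline M$ with Chern form $\alpha$, and let $q\geqslant1$. Then
\begin{multline*}
\sum_{j=q}^n(-1)^{j-q}h^j(M,kF)\\
\leqslant(-1)^qk^n\Big(\int_{M(\geqslant q)}\frac{\alpha^n}{n!}+\int_X\int_{T_x(\geqslant q)}\frac{\theta\wedge(\alpha+t\,d\theta)^{n-1}}{(n-1)!}\,dt\Big)+o(k^n).
\end{multline*}
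Here $M(\geqslant q)$ is the set where $\alpha$ has at least $q$ negative eigenvalues, and $T_x(\geqslant q)$ is the set of $t>0$ for which the same holds for $\alpha+t\,d\theta$ on $H_xX$.

We apply this to an integral multiple of $Q$. Then $M(\geqslant q)=M$, and the boundary term is $\Phi(s_q)-\Phi(-\sigma')$. By Proposition \ref{p:G} we have $h^j(M,kQ)=h^j(kG,kQ)$ for $j\geqslant1$, and this is zero for $j=n$. Using \eqref{e:table}, move the term $j=n-1$ to the right. We find that the left side of \eqref{e:top} is at most
\[
(-1)^qk^n\Big[(-1)^n\Big(a(P')+\frac1{n!}\int_M\omega'^{\,n}\Big)+\Phi(s_q)-\Phi(-\sigma')\Big]+o(k^n).
\]
By \eqref{e:excess2} the bracket is $\Phi(s_q)-\Phi(\nu_-)$. This proves \eqref{e:top}.

Inequality \eqref{e:top} also holds for $q=n-1$, since its left side is then empty and $(-1)^{n-1}\cD\geqslant0$ for $s\leqslant s_{n-1}$. To obtain \eqref{e:low}, add $(-1)^q$ times the formula of Theorem \ref{t:RR} to \eqref{e:top} in degree $q+1$.
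\end{proof}

\section{Lower bounds in terms of the Chern class}

Write $\beta(L)=\sum_{q=1}^{n-2}h^q_b(L)$. The upper bound in Theorem \ref{t:size} follows from Proposition \ref{p:lip} by comparison with the trivial bundle. If $S=\emptyset$, then $\norm L=0$ for all $L$ and there is nothing more to prove. We assume from now on that $S\neq\emptyset$.

Fix a model $M_0$ on which the ideal of $S$ becomes $\cO(-Z)$ for an effective divisor $Z$. Then $-Z$ is nef. In this section we consider only models dominating $M_0$. For a nef extension $P$ put
\[
d(P)=Z\cdot P\cdot(-Z)^{n-2}\geqslant0.
\]
This number is unchanged by pulling back to a higher model. All constants below are independent of $L$.

\begin{lem}\label{l:degree}
There is $c_0>0$ such that $d(P)+d(P')\geqslant c_0\norm L$ for all nef extensions $P$ of $L$ and $P'$ of $L^{-1}$.
\end{lem}

\begin{proof}
Put $P$ and $P'$ on a common model and let $d=d(P)+d(P')$. The divisor $G=-P-P'$ is effective. Denote by $P_0$, $P_0'$ and $G_0=\sum g_iE_i$ the direct images on $M_0$. The projection formula gives
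\[
d=G\cdot(-Z)^{n-1}=\sum_ig_i\,E_i\cdot(-Z)^{n-1}.
\]
The integers $E_i\cdot(-Z)^{n-1}$ are nonnegative. Over each $y\in S$ at least one is positive, since the part of $Z\cdot(-Z)^{n-1}$ over $y$ is the multiplicity of $V$ at $y$. So over each $y$ there is a component with $g_i\leqslant d$.

By the negativity lemma, the pull-back of $P_0$ is the sum of $P$ and an effective divisor exceptional over $M_0$. Restricting to the strict transform of $E_i$, we see that $P_0|_{E_i}$ is pseudoeffective. The same holds for $P_0'|_{E_i}$. Fix an ample $H$ on $M_0$ and let $a_{ij}=E_i\cdot E_j\cdot H^{n-2}$. Then
\begin{equation}\label{e:deg}
0\leqslant P_0\cdot E_i\cdot H^{n-2}\leqslant(P_0+P_0')\cdot E_i\cdot H^{n-2}=-\sum_ja_{ij}g_j.
\end{equation}
For $i\neq j$ we have $a_{ij}\geqslant0$, with strict inequality when $E_i$ meets $E_j$. So \eqref{e:deg} gives $a_{ij}g_j\leqslant|a_{ii}|g_i$. The fibres of $\pi$ are connected, hence all $g_j$ are at most $Cd$.

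Now \eqref{e:deg} shows that the pseudoeffective classes $P_0|_{E_i}$ have degree at most $Cd$. On the pseudoeffective cone the degree dominates any norm, so $|P_0|\leqslant Cd$ in $N(M_0)$. By Lemma \ref{l:class} we get $\norm L\leqslant Cd$.
\end{proof}

\begin{prop}\label{p:lower}
There is $c_1>0$ such that $\liminf_{k\to\infty}k^{-n}\beta(L^k)\geqslant c_1\norm L^n$ for all $L$.
\end{prop}

\begin{proof}
We use the following inequality of Cuong--Schenzel--Trung \cite{CST78}. Let $\cM$ be a finite module of dimension $n$ over a local ring, whose local cohomology has finite length in degrees less than $n$. Then for every parameter ideal $\fq$,
\begin{equation}\label{e:CST}
\ell(\cM/\fq\cM)\leqslant e(\fq,\cM)+\sum_{i=0}^{n-1}\binom{n-1}i\ell\big(H^i_{\mathfrak m}(\cM)\big),
\end{equation}
where $e(\fq,\cM)$ is the Hilbert--Samuel multiplicity.

At each $y\in S$ fix a system of parameters $x_1,\dots,x_n$ of $\cO_{V,y}$, and let $\fq_t=(x_1^t,\dots,x_n^t)$. In what follows, lengths and multiplicities are computed at the points of $S$ and summed. Let $e_0$ be the multiplicity of $\fq_1$. The sheaf $\cM=\cL^{[k]}$ has rank one and depth at least two. So \eqref{e:KR} and \eqref{e:CST} give
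\begin{equation}\label{e:up}
\ell(\cM/\fq_t\cM)\leqslant e_0t^n+2^{n-1}\beta(L^k).
\end{equation}

Let $P$ be an ample extension and let $\cN=\pi_*\cO(kP)\subset\cM$. The module $\fq_t\cM/\fq_t\cN$ is a quotient of $(\cM/\cN)^{\oplus n}$. Hence
\begin{equation}\label{e:mid}
\ell(\cM/\fq_t\cM)\geqslant\ell(\cN/\fq_t\cN)-n\,\ell(\cM/\cN).
\end{equation}
Take $t=\lambda k$ with $\lambda>0$ rational. We have $\fq_t\cN\subset\pi_*\cO(kP-tZ)$. For large $k$, both $kP$ and $kP-tZ$ have no higher cohomology, by \eqref{e:van}. So \eqref{e:chi} yields
\[
\ell(\cN/\fq_t\cN)\geqslant\chi(tZ,kP)=\frac{k^n}{n!}\big(P^n-(P-\lambda Z)^n\big)+O(k^{n-1}).
\]
Since $P$ and $-Z$ are nef,
\[
P^n-(P-\lambda Z)^n=\lambda Z\cdot\sum_jP^j\cdot(P-\lambda Z)^{n-1-j}\geqslant\lambda^{n-1}d(P).
\]
Combining this with \eqref{e:up} and \eqref{e:mid}, we obtain
\begin{equation}\label{e:key}
2^{n-1}\liminf_{k\to\infty}\frac{\beta(L^k)}{k^n}\geqslant\frac{\lambda^{n-1}d(P)}{n!}-e_0\lambda^n-n\,a(P).
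\end{equation}
By continuity this holds for all real $\lambda\geqslant0$. By \eqref{e:sym2} the left side is the same for $L$ and $L^{-1}$. So \eqref{e:key} also holds with $P$ replaced by an ample extension $P'$ of $L^{-1}$.

Lemma \ref{l:fujita} provides $P$ and $P'$ with $a(P)$ and $a(P')$ arbitrarily small. By Lemma \ref{l:degree}, one of $d(P)$, $d(P')$ is at least $c_0\norm L/2$. With $\lambda=c_0\norm L/(4e_0\,n!)$ we conclude that the left side of \eqref{e:key} is at least $e_0\lambda^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:size}]
It remains to make Proposition \ref{p:lower} uniform. Let $\mathcal H'\subset\mathcal H$ be the span of the classes of CR line bundles. We may assume that $\mathcal H'\neq0$. Given $0<\varepsilon<1$, choose CR line bundles $L_1,\dots,L_r$ with nonzero classes whose directions are $\varepsilon$-dense in the unit sphere of $\mathcal H'$.

Let $R=\norm L$ be large in terms of $\varepsilon$. There are $j$ and $k$ with
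\[
R/2\leqslant k\norm{L_j}\leqslant R,\qquad1+\norm{L\otimes L_j^{-k}}\leqslant2\varepsilon R.
\]
Propositions \ref{p:lip} and \ref{p:lower} give
\[
\beta(L)\geqslant\beta(L_j^k)-C\varepsilon R^n\geqslant\big(2^{-n-1}c_1-C\varepsilon\big)R^n,
\]
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so small that the coefficient is positive. Bounded values of $R$ are absorbed in the additive constant.
\end{proof}

\section{Examples}

\subsection{Hypersurfaces in a cone over an abelian surface}
Let $Y$ be an abelian surface, $N$ an ample line bundle and $F$ any line bundle on $Y$. Give both bundles metrics with translation invariant curvature. Let $r$ be the fibre norm of $N^{-1}$, let $X=\{r=1\}$ and $\theta=d^c\log r^2$, and let $L$ be the pull-back of $F$ with its Chern connection. The roots $s_1\geqslant s_2$ are constant and solve $(F+sN)^2=0$.

The disc bundle $M$ is a model, and $E$ is its zero section. For rational $t>s_1$ and $\varepsilon>0$, multiply the pulled back metric by $r^{-2t}e^{-\varepsilon(r^2-1)}$. This makes $F-tE$ a positive extension of frequency $t+\varepsilon$. Thus $\nu_+=s_1$, and in the same way $\nu_-=s_2$. Corollary \ref{c:five} gives
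\[
\lim_{k\to\infty}\frac{h^1_b(L^k)}{k^3}=-\frac12\int_{s_2}^{s_1}(F+sN)^2\,ds=\frac{2\big((F\cdot N)^2-F^2N^2\big)^{3/2}}{3\,(N^2)^2}.
\]
This agrees with the Fourier decomposition $H^1_b(X,L^k)=\bigoplus_mH^1(Y,kF+mN)$.

Let $Y$ be the square of an elliptic curve, with fibres $f_1,f_2$ and diagonal $\Delta$. For $N=f_1+f_2$ and $F=f_1+\Delta$ the limit is $5\sqrt5/6$. Irrational limits arising in this way are familiar from \cite{CHST05}.

Now replace $X$ by the boundary of any strongly pseudoconvex neighbourhood of the zero section, and $h$ by any metric. The circle symmetry is lost and the Morse integral in \eqref{e:HM} may change. By \eqref{e:KR} and Theorem \ref{t:RR}, the integral of $\cD$ between the critical frequencies keeps the same value.

\subsection{Boundaries of Stein manifolds}
Let $n=3$ and suppose that $V$ is smooth, for instance a ball. Then $h^1_b(L^k)=0$ for all $k$ by \eqref{e:KR}, and Corollary \ref{c:five} becomes
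\[
\int_X\Big(\int_{s_1}^{\nu_+}|\cD|\,ds+\int_{\nu_-}^{s_2}|\cD|\,ds\Big)d\mu=\frac16\int_X(s_1-s_2)^3\,d\mu.
\]
The right side is positive unless the curvature of $L$ is everywhere proportional to the Levi form. So for a general metric, even on the trivial bundle over the sphere, the critical frequencies in Theorem \ref{t:RR} cannot be replaced by the extreme roots of $\cD$.

\end{document}
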